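\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{conj}[lemma]{Conjecture}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\coker}{\operatorname{coker}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\cone}{\operatorname{cone}}
\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
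\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}

\title{Ranks of maximal Cohen--Macaulay modules on hypersurfaces in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, in any fixed positive characteristic, a nonfree maximal Cohen--Macaulay module on a hypersurface whose singular locus has codimension $c$ has rank at least $2^{c^{1-o(1)}}$. The bound does not depend on the equation, on its multiplicity, or on the number of generators of the module. The Buchweitz--Greuel--Schreyer Conjecture predicts about $2^{c/2}$. The proof compares the homology of tensor powers of a matrix factorization on generic sections of different dimensions.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the following conjecture \cite[Conjecture A]{bgs}.

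\begin{conj}[Buchweitz--Greuel--Schreyer]\label{conj:bgs}
Let $P$ be a regular local ring with algebraically closed residue field, and let $P/f$ be a hypersurface whose singular locus has codimension $c$. Every nonfree maximal Cohen--Macaulay $P/f$-module has rank at least $2^{\lfloor (c-2)/2\rfloor}$.
\end{conj}

By a theorem of Eisenbud \cite{eisenbud}, a maximal Cohen--Macaulay (MCM) module over $P/f$ is the cokernel of a square matrix $\phi$ that belongs to a \defi{matrix factorization} $\phi\psi=\psi\phi=f\cdot\mathrm{id}$. Two numbers are attached to it: the \defi{size} of $\phi$, and the \defi{rank} $r$ of the module. When $f$ is prime, $\det\phi$ is a unit times $f^r$. Conjecture~\ref{conj:bgs} is about the rank, which can be far smaller than the size. For instance, a linear matrix on a hypersurface of degree $d$ has size $dr$. A lower bound for the size therefore says nothing about the rank once the multiplicity of $f$ is large.

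The conjecture is known for quadrics and simple singularities \cite{knorrer}, and for homogeneous $f$ when the predicted bound is at most $4$ \cite{tripathi,rt}. Erman \cite{erman} proved it for forms of given degree and strength whose secondary strength is large. For Ulrich bundles in characteristic zero there are a linear bound in every degree \cite{lrt} and the conjectured bound in even degree \cite{drv}. See \cite{eps,bw} for related conjectures. For an arbitrary module on an arbitrary hypersurface, the best published bound that we know is the linear inequality $2r+1\geq c$ of Bruns \cite{bruns}. In positive characteristic we replace it by a nearly exponential one.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $P$ be a regular local ring of characteristic $p>0$, let $f\in P$ be a prime element, and let $M$ be a nonfree MCM $P/f$-module of rank $r$. If the nonfree locus of $M$ has codimension at least $c\geq 3$ in $\operatorname{Spec}P/f$, then
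\[
1+\log_2 r\ \geq\ \frac{c}{p\cdot\exp\bigl(C\sqrt{\log c\,\log\log c}\,\bigr)}.
\]
\end{thm}

The nonfree locus lies in the singular locus, and a hypersurface that is regular in codimension one is a domain. So Theorem~\ref{thm:main} applies in the setting of Conjecture~\ref{conj:bgs}: for fixed $p$ and $\epsilon>0$, the rank is at least $2^{c^{1-\epsilon}}$ once $c$ is large, uniformly in $f$. For quadrics the minimal rank is the conjectured one, so the exponent $1-\epsilon$ cannot be raised above $1$. It also follows that arithmetically Cohen--Macaulay bundles of rank below $2^{n^{1-o(1)}}$ split on every smooth hypersurface in $\PP^n$, whatever its degree (Corollary~\ref{cor:acm}).

This does not prove Conjecture~\ref{conj:bgs}. We obtain $c^{1-o(1)}$ where the conjecture has $c/2$, and our method says nothing in characteristic zero.

The starting point is Walker's proof of the Total Rank Conjecture \cite{walker}. Write $h(Z)$ for the length of the homology of a free complex $Z$ over an $n$-dimensional regular local ring. For resolutions, Walker establishes
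\[
2^n\,h(Z)\ \leq\ h(Z\otimes Z)\ \leq\ \rank(Z)\,h(Z).
\]
VandeBogert \cite{vandebogert} recently used a Tate construction to prove these inequalities in characteristic $2$ for all differential modules with a free flag. There are two obstacles to applying this to $A=\End(X)$, where $X$ is a matrix factorization. First, the right-hand inequality needs the flag, which $A$ need not have, and the resulting rank bound is false without a flag \cite{abi,bv}. Second, the right-hand inequality involves the size of $X$ rather than $r$.

We address the first obstacle by working with generic sections of many dimensions at once.

\begin{defn}\label{defn:scale}
Let $R$ be a regular local ring of dimension $n$, and let $\fq\subseteq R$ be a parameter ideal of colength $\mu$. Let $B_j$ be the $j$-dimensional ring cut out by $n-j$ generic elements of $\fq$. The \defi{$j$th scale} of $X$ is $\sigma_j:=\bigl(h(A\otimes B_j)/\mu\bigr)^{1/j}$.
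\end{defn}

The Tate construction shows that the $q$th tensor power of $A$, for $q$ a power of $p$, has scale at least $q\sigma_j$ on a $j$-dimensional section. We show that its scale is also bounded above in terms of the scale of $A$ itself on a somewhat larger section. This leads to the following principle:
\begin{equation}\label{eqn:principle}
\text{\emph{If $r$ is small, then $\sigma_j$ must grow quickly with $j$.}}
\end{equation}
On the other hand, $\fq$ can be chosen so that the scales vary by only a polynomial factor. The precise statement is below; the terms are defined in \S\ref{sec:notation}.

\begin{thm}\label{thm:growth}
Let $X$ be an isolated factorization of rank $r$ in $n\geq\max(p,1088)$ variables. Set
\[
L=10+12\log_2n+4\log_2r\qquad\text{and}\qquad b=\lceil 15\log_2 n\rceil+1.
\]
After replacing $X$ by a Frobenius pullback, there is a parameter ideal $\fq$ such that:
\begin{enumerate}
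\item $n^2\leq\sigma_j\leq 16n^6$ for $L\leq j\leq n$;
\item $\sigma_{bj}\geq\dfrac{j}{24\,b\,p\,L}\,\sigma_j$ for $L\leq j\leq n/b$.
\end{enumerate}
\end{thm}

These two conclusions are incompatible when $L$ is much smaller than $n$, and this gives Theorem~\ref{thm:main}.

To deal with the second obstacle, we replace each tensor factor $\phi$ by an independent generic submatrix with $r$ fewer rows and columns. The cokernels of these submatrices meet properly. The homology of the tensor power is then bounded by intersection numbers, and these depend on $r$ but not on the size (Lemma~\ref{lem:minors}). This is why $L$ involves only the rank.

\begin{remark}
Several ingredients are adapted from other sources. Lemma~\ref{lem:tate} follows VandeBogert's argument for $p=2$, which in turn reflects the Tate diagonal of Nikolaus and Scholze \cite{ns}. A related inequality for group actions at odd primes, due to VandeBogert and Walker, is announced in \cite{vandebogert}. The choice of $\fq$ uses the orthogonality argument of Boucksom, Demailly, P\u aun and Peternell \cite[\S4]{bdpp} and an argument of Brian\c con--Skoda type. Lemma~\ref{lem:lech} is a variant of Lech's inequality. Pushing forward along the multiplication of binary forms, as in Lemma~\ref{lem:binary}, is a device of Eisenbud and Schreyer \cite{es}.
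\end{remark}

\section{Notation}\label{sec:notation}

Let $k$ be an algebraically closed field of characteristic $p>0$. Let $R=k[[x_1,\dots,x_n]]$ with $n\geq2$, and let $\fm$ be its maximal ideal. We write $\len$ for length, $\mult$ for Hilbert--Samuel multiplicity, $I_a(\phi)$ for the ideal of $a\times a$ minors of $\phi$, and $K(c_1,\dots,c_i)$ for a Koszul complex. For a local ring $B$ and indeterminates $t$, we let $B(t)$ be the localization of $B[t]$ at the extension of the maximal ideal. Base change to $B(t)$ preserves lengths.

A \defi{periodic complex} is a $\ZZ/2$-graded module with an odd endomorphism of square zero. It is \defi{finite free} if the underlying module is. We regard bounded complexes as periodic by reducing the grading mod $2$. We write $h(Z)$ for the length of the total homology $H(Z)$; it is subadditive on short exact sequences.

\begin{remark}\label{rmk:basic}
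We will use the following elementary facts freely.
\begin{enumerate}
\item If $G$ is a bounded complex of finite free modules, then $h(Z\otimes G)\leq\rank(G)\,h(Z)$, where $\rank(G)$ is the total rank. To see this, filter $G$ by homological degree.
\item We have $h(Z\otimes K(c^a))\leq a\,h(Z\otimes K(c))$. If $h(Z)<\infty$, then
\[
h(Z\otimes K(c))=2h(Z)-2\len(cH(Z)).
\]
\item If $Z$ is finite free, then $Z\otimes-$ preserves quasi-isomorphisms of bounded complexes.
\item Over a regular local ring, an acyclic finite free periodic complex is contractible, since its cokernels are arbitrarily high syzygies and hence free.
\item Let $q$ be a power of $p$. The \defi{Frobenius pullback} $Z^{(q)}$ of a finite free complex is obtained by raising the entries of the differential to the $q$th power. Over a regular local ring of dimension $n$, Frobenius is flat and multiplies lengths by $q^n$ \cite{kunz}. Thus $h(Z^{(q)})=q^nh(Z)$.
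\end{enumerate}
\end{remark}

Let $X=(\phi\colon F_1\to F_0,\ \psi\colon F_0\to F_1)$ be a matrix factorization of a nonzero $f\in\fm$. Then $A=\End(X)$ is a finite free periodic complex and a differential algebra, with unit $1$. We call $X$ an \defi{isolated factorization of rank $r$} if:
\begin{itemize}
\item $X\neq0$, and all entries of $\phi$ and $\psi$ lie in $\fm$;
\item $h(A)<\infty$;
\item $\det\phi$ is a unit times $f^r$.
\end{itemize}
We write the size of $X$ as $r+s$, so that $r,s\geq1$. Frobenius pullbacks of $X$ are again isolated factorizations of rank $r$.

Given a parameter ideal $\fq=(g_1,\dots,g_n)\subseteq R$, set $\mu=\len(R/\fq)$. Take an $n\times n$ matrix $t=(t_{ab})$ of indeterminates, and put
\[
y_a=\sum_b t_{ab}g_b,\qquad B_n=R(t),\qquad B_j=B_n/(y_{j+1},\dots,y_n).
\]
The ring $B_n$ is regular, and $B_j$ is a complete intersection of dimension $j$. Each of the regular sequences $y_1,\dots,y_j$ and $g_1,\dots,g_j$ generates $\fq B_j$, and $\len(B_j/\fq B_j)=\mu$. For a finite free periodic complex $Z$ over $R$ we set
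\[
h_j(Z):=h(Z\otimes B_j)=h\bigl(Z\otimes B_n\otimes K(y_{j+1},\dots,y_n)\bigr).
\]
Thus $h_j(A)=\sigma_j^{\,j}\mu$.

\section{Basics on generic sections}

The rings $B_j$ can be very singular. The next lemma shows that, because they are generic, they still satisfy a form of Lech's inequality.

\begin{lemma}\label{lem:lech}
Let $1\leq j\leq n$, and let $J\subseteq B_j$ be primary to the maximal ideal. Then
\[
\mult(J)\leq j!\,n^j\bigl(\len(B_j/J)+\mu\bigr).
\]
\end{lemma}

\begin{proof}
Let $\tilde J\subseteq B_n$ be the preimage of $J$. Let $q$ be a power of $p$, and put $\bar B=B_j/J^{[q]}$. Introduce variables $\tau_a$ for $a>j$, subject to $\tau_a^q=0$. The substitution $t_{ab}\mapsto t_{ab}+\tau_at_{jb}$ for $a>j$ defines an $R$-algebra map $B_n\to B_n[\tau]$. It reduces to the identity modulo $\tau$, so it fixes $q$th powers. It therefore induces a ring map
\[
\Psi\colon B_n/\tilde J^{[q]}\to\bar B[\tau],\qquad \Psi(y_a)=\tau_ay_j\quad(a>j).
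\]

Order the exponents $\alpha\in\{0,\dots,q-1\}^{n-j}$ lexicographically. Filter $B_n/\tilde J^{[q]}$ by the ideals generated by the monomials $y^\gamma$ in $y_{j+1},\dots,y_n$ with $\gamma\geq\alpha$. Taking the coefficient of $\tau^\alpha$ in $\Psi$ gives a $B_n$-linear surjection from the $\alpha$th subquotient onto $y_j^{|\alpha|}\bar B$. Since $|\alpha|\leq qn$, we get
\[
q^n\len(B_j/J)=\len(B_n/\tilde J^{[q]})\geq q^{n-j}\bigl(\len\bar B-qn\len(\bar B/y_j\bar B)\bigr).
\]

Put $u_i=q^{-i}\len(B_i/J^{[q]}B_i)$ for $0\leq i\leq j$. The inequality above, applied to $JB_i$, gives $u_i\leq\len(B_j/J)+nu_{i-1}$. Also $u_0\leq\mu$. Hence $u_j\leq n^j(\len(B_j/J)+\mu)$. Finally $J^{[q]}\subseteq J^q$, so letting $q\to\infty$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:tate}
Let $Z$ be a finite free periodic complex over $R$ with $h(Z)<\infty$, and let $q$ be a power of $p$. Then
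\[
h_j(Z^{(q)})\geq q^jh_j(Z)\qquad\text{and}\qquad h_j(Z^{\otimes q})\geq q^jh_j(Z).
\]
\end{lemma}

\begin{proof}
We may assume $q=p$, and we work over $B=B_n$. Write $K=K(y_{j+1},\dots,y_n)$, so that $K^{(p)}=K(y_{j+1}^p,\dots,y_n^p)$. By Remark~\ref{rmk:basic}(2), $h(W\otimes K^{(p)})\leq p^{n-j}h(W\otimes K)$ for every $W$. The first inequality now follows from $h(Z^{(p)}\otimes K^{(p)})=p^nh(Z\otimes K)$. For the second it suffices to prove
\begin{equation}\label{eqn:smith}
h(Z^{\otimes p}\otimes K^{(p)})\geq p^nh(Z\otimes K).
\end{equation}

Let $W$ be any finite free periodic complex over $B$. Let $\tau$ be the cyclic permutation of $V=W^{\otimes p}$, with the usual signs, and let $\Nm=1+\tau+\dots+\tau^{p-1}$. Define a finite free periodic complex over $B(u)$ by
\[
T(W)=(V\oplus V[1])\otimes B(u),\qquad\text{with differential }\begin{pmatrix}d_V&u\Nm\\1-\tau&-d_V\end{pmatrix}.
\]
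This is a functor on chain maps, and it takes multiplication by $c\in B$ to multiplication by $c^p$.

\emph{Semicontinuity.} For every bounded complex $G$ of finite free modules,
\begin{equation}\label{eqn:semi}
h(T(W)\otimes G)\leq 2h(V\otimes G).
\end{equation}
To see this, assume that the right side is finite. The complex $T(W)\otimes G$ is defined over the localization of $B[u]$ at $(\fm,u)$; let $\mathcal H$ be its homology there. At $u=0$ the complex is the cone of $1-\tau$ on $V\otimes G$. So $\len(\mathcal H/u\mathcal H)\leq2h(V\otimes G)$, and $\dim\mathcal H\leq1$. The left side of \eqref{eqn:semi} is the length of $\mathcal H$ at the prime generated by $\fm$. By the associativity formula it is at most the multiplicity of $u$ on $\mathcal H$, and hence at most $\len(\mathcal H/u\mathcal H)$. In particular, $T$ takes contractible complexes to contractible complexes.

\emph{Exactness.} Let $0\to W'\to W\to W''\to0$ be an exact sequence of finite free periodic complexes. Filter $V$ by the number of tensor factors in $W'$. The two extreme subquotients are $W'^{\otimes p}$ and $W''^{\otimes p}$. The others have the form $V'\otimes k[\ZZ/p]$. They contribute contractible complexes, because the periodic complex $(1-\tau,u\Nm)$ on $k(u)[\ZZ/p]$ is acyclic. So $T(W)/T(W')\to T(W'')$ is a homotopy equivalence.

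It follows that $T$ preserves direct sums up to homotopy. It is therefore additive on maps up to homotopy, and it preserves homotopy. Now let $a\colon W'\to W$ be a chain map, and consider the exact sequence
\[
0\to W'\to W\oplus\cone(\mathrm{id}_{W'})\to\cone(a)\to0.
\]
It gives $T(\cone a)\simeq\cone T(a)$. Applying this repeatedly to multiplication maps, we get
\begin{equation}\label{eqn:tk}
T(Z\otimes K)\simeq T(Z)\otimes K^{(p)}.
\end{equation}

\emph{Homology.} Let $F^*$ denote base change along the flat map $B\to B(u)$, $c\mapsto c^p$. A homogeneous cycle $z\in W$ gives two cycles $(z^{\otimes p},0)$ and $(0,z^{\otimes p})$ in $T(W)$. Viewing $z$ as a map from $B$ or $B[1]$, we see that their classes depend additively and $p$-linearly on the class of $z$. So there is a natural map
\[
\Phi_W\colon F^*H(W)^{\oplus2}\to H(T(W)).
\]
We show that $\Phi_W$ is bijective, by induction on the projective dimension of $H(W)$. This is clear if $W$ has zero differential. If $H(W)$ is free, then $W$ is homotopy equivalent to such a complex.

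In general, choose a finite free $G$ with zero differential and a map $G\to W$ that is onto on homology. Complete it to a triangle $W'\to G\to W$. Then $0\to H(W')\to G\to H(W)\to0$ is exact, and $\Phi_{W'}$ is bijective by induction. By flatness, $H(T(W'))\to H(T(G))$ is injective. Its cokernel is therefore $H(T(W))$, and $\Phi_W$ is bijective.

We conclude that $h(T(Z\otimes K))=2p^nh(Z\otimes K)$. Together with \eqref{eqn:semi} and \eqref{eqn:tk}, this proves \eqref{eqn:smith}.
\end{proof}

We now choose $\fq$. We use three results from the literature, all valid in characteristic $p$.
\begin{itemize}
\item For a graded family of $\fm$-primary ideals $\fa_m$, the limits of $\mult(\fa_m)/m^n$ and of $n!\len(R/\fa_m)/m^n$ exist and are equal \cite[Theorem 3.8]{lm}; see also \cite{mustata,cutkosky}.
\item For nef $\mathbb Q$-divisors $\Gamma,\Gamma'$ on an $n$-dimensional projective variety, we have Siu's inequality $\vol(\Gamma-\Gamma')\geq\Gamma^n-n\Gamma^{n-1}\Gamma'$ \cite[Theorem 2.2.15]{laz}.
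\item For a proper surjection $Y\to\operatorname{Spec}R$, the map $R\to\mathbf R\Gamma(Y,\cO_Y)$ splits in the derived category \cite[Theorem 1.4]{bhatt}.
\end{itemize}

\begin{prop}\label{prop:choice}
Let $X$ be an isolated factorization, and assume $p\leq n$. After replacing $X$ by a Frobenius pullback, there are a parameter ideal $\fq$ and a positive integer $\delta\leq8n^6$ such that:
\begin{enumerate}
\item $g^\delta\cdot1$ is a boundary in $A$ for every $g\in\fq$;
\item $\sigma_j\geq n^2$ for $1\leq j\leq n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\partial$ be the matrix of the differential from the odd to the even part of $A$, and let $\nu$ be its rank. Let $(\partial\,|\,1)$ be obtained by adjoining the unit as a column. This matrix also has rank $\nu$, since $A$ is generically acyclic. Put
\[
\fb=I_\nu(\partial),\qquad\fc=I_\nu(\partial\,|\,1).
\]
The ideal $\fb$ is $\fm$-primary, because $A$ is contractible at every nonmaximal prime. Choosing a basis that contains $1$ and expanding minors shows that $\fb\subseteq\fm\fc$.

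View $\fb$ and $\fc$ as ideal sheaves on $\PP^n$, cosupported at one point. On the normalized blowup $\pi\colon Y\to\PP^n$ of $\fb\fc$ they define effective divisors $E_\fb$ and $E_\fc$. Put
\[
D=E_\fb-E_\fc,\qquad\fa_m=\pi_*\cO_Y(-mD).
\]
The $\fa_m$ form a graded family with $\fb^m\subseteq\fa_m\subseteq\fm^m$. Let $v=\lim\mult(\fa_m)/m^n$, so that $v\geq1$.

\emph{Step 1: orthogonality.} Choose $a$ with $\fm^a\subseteq\fb$, and let $\Lambda$ be the pullback of $\cO(a)$. Since $\fm^{am}\subseteq\fa_m$, the sheaf $\fa_m(am)$ is globally generated, and its sections have codimension $\len(R/\fa_m)$ in $H^0(\cO(am))$. Hence $\vol(\Lambda-D)=\Lambda^n-v$.

On a normal model over $Y$ where $\fa_m$ is invertible, write its divisor as $mH$. Then $H-D$ is effective. The classes
\[
\beta=\Lambda-H,\qquad\alpha_1=\Lambda-E_\fb,\qquad\alpha_2=\Lambda-E_\fc
\]
are nef, and each is $\Lambda$ minus an effective divisor. So all intersection numbers among $\Lambda,\beta,\alpha_1,\alpha_2$ lie in $[0,\Lambda^n]$. For rational $0<\epsilon<1$ we have
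\[
\beta+\epsilon(H-D)=\bigl((1-\epsilon)\beta+\epsilon\Lambda+\epsilon\alpha_1\bigr)-\epsilon\alpha_2,
\]
and this class is $\Lambda-D$ minus an effective divisor. Siu's inequality gives
\[
\Lambda^n-v\ \geq\ \beta^n+n\epsilon\,\beta^{n-1}(H-D)-O(\epsilon^2),
\]
with an implied constant independent of $m$. Here $\beta^n=\Lambda^n-\mult(\fa_m)/m^n$. Letting $m\to\infty$ and then $\epsilon\to0$, we find that $\beta^{n-1}(H-D)\to0$. Meanwhile $\beta^{n-1}H=\mult(\fa_m)/m^n\to v$.

We can therefore fix a power $m$ of $p$ with $\beta^{n-1}D\geq\mult(\fa_m)/2m^n$. Let $\fq$ be a minimal reduction of $\fa_m$, so that $\mu=\mult(\fa_m)$. The number $m^{n-1}\beta^{n-1}E_\fb$ is the mixed multiplicity of $n-1$ copies of $\fq$ with one copy of $\fb$. This is the multiplicity of $\fb$ on the generic curve $B_1$. The same holds for $\fc$, with the convention that the unit ideal has multiplicity $0$. Thus
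\begin{equation}\label{eqn:orth}
m\bigl(\mult(\fb B_1)-\mult(\fc B_1)\bigr)\geq\mu/2.
\end{equation}

\emph{Step 2: annihilation.} Let $g\in\fq$, and let $Y_R=Y\times_{\PP^n}\operatorname{Spec}R$. The two ideals of minors attached to $A^{(m)}$ are $\fb^{[m]}$ and $\fc^{[m]}$. On $Y_R$ the first is locally generated by a single minor, and $g\,\fc^{[m]}\cO\subseteq\fb^{[m]}\cO$. By Cramer's rule, $g\cdot1$ is locally a boundary in $A^{(m)}\otimes\cO_{Y_R}$. So $g$ kills the homology of this algebra over every affine open set.

The closed fiber of $Y_R$ has dimension at most $n-1$, so $Y_R$ is covered by $n$ affine open sets. Let $\check C$ be the \v Cech complex of $\cO$ for this cover. Then $A^{(m)}\otimes\check C$ has a filtration with $n$ subquotients, and $g$ kills the homology of each. Hence $g^n$ kills $H(A^{(m)}\otimes\check C)$. Since $R\to\check C$ splits in the derived category, $H(A^{(m)})$ is a summand of this module. So $g^n\cdot1$ is a boundary in $A^{(m)}$.

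\emph{Step 3: the lower bound.} Let $q_1$ and $q_2$ be the least powers of $p$ with $q_1\geq4n$ and $q_2\geq2n^2$. Put $A'=A^{(mq_1)}$, and let $I\subseteq B_1$ be the annihilator of the class of $1$ in $H(A'\otimes B_1)$. Multilinearity of minors gives $I\,\fc^{[mq_1]}\subseteq\fb^{[mq_1]}B_1$. In dimension one, multiplicity is additive on products of ideals. So \eqref{eqn:orth} gives $\mult(I)\geq q_1\mu/2\geq2n\mu$. By Lemma~\ref{lem:lech},
\[
h_1(A')\geq\len(B_1/I)\geq\mu.
\]
Remark~\ref{rmk:basic}(1) now gives $h_j(A')\geq2^{1-j}\mu$, and Lemma~\ref{lem:tate} gives
\[
h_j(A^{(mq_1q_2)})\geq(q_2/2)^j\mu\geq n^{2j}\mu.
\]
Replace $X$ by $X^{(mq_1q_2)}$. Then (2) holds. By Step 2, (1) holds with $\delta=nq_1q_2\leq8p^2n^4\leq8n^6$.
\end{proof}

\section{Basics on tensor powers}

In this section we bound $h_j(A^{\otimes q})$ from above. We fix an isolated factorization $X$ of rank $r$ and size $r+s$, a parameter ideal $\fq$, and an integer $\delta$ such that $g^\delta\cdot1$ is a boundary in $A$ for all $g\in\fq$. Put $\fd=I_s(\phi)$. The first two lemmas remove all dependence on $s$.

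\begin{lemma}\label{lem:fitting}
If $g\in R$ and $g\cdot1$ is a boundary in $A$, then $g^{r^2}\in\fd$.
\end{lemma}

\begin{proof}
We have $\phi^{-1}=\psi/f$, and $\det\phi$ is a unit times $f^r$. So Jacobi's formula for the minors of an inverse matrix gives $\fd=I_r(\psi)$. Applying $\bigwedge^r$ to $\phi\psi=f$ shows that $f^r\in\fd$.

By hypothesis $g=\phi\alpha+\beta\psi$ on $F_0$, for some matrices $\alpha,\beta$. Localize at an associated prime of $R/f$. There $X$ is contractible, so it is a direct sum of $s$ copies of $(1,f)$ and $r$ copies of $(f,1)$. Modulo $f$, the map $\beta\psi$ kills the direct summand $\im\phi$, and it acts as $g$ on the quotient, which is free of rank $r$. Hence the trace of $\bigwedge^r(\beta\psi)$ equals $g^r$ at every associated prime of $R/f$, and therefore in $R/f$. This trace lies in $I_r(\psi)$. So $g^r\in\fd+(f)$, and $g^{r^2}\in\fd+(f^r)=\fd$.
\end{proof}

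\begin{lemma}\label{lem:minors}
Let $\rho\geq2\delta r^2+2r$. Suppose that $2q\leq j$ and that $c_1,\dots,c_j\in\fq B_j$ is a system of parameters. Then
\[
h\bigl(A^{\otimes q}\otimes B_j/(c)\bigr)\leq\rho^{2q}\len\bigl(B_j/(c)\bigr).
\]
\end{lemma}

\begin{proof}
Place $F_i$ in degree $i$. This gives $A^{\otimes q}$ a $\ZZ$-grading for which the differential is $d_-+d_+$. Here $d_-$ comes from $\phi$ and has degree $-1$, while $d_+$ comes from $\psi$ and has degree $1$. On the finite length module $A^{\otimes q}\otimes B_j/(c)$, taking lowest degree terms shows that $\len\im(d_-+d_+)\geq\len\im d_-$. So deleting $d_+$ can only increase $h$. Up to a shift and signs, $(A^{\otimes q},d_-)$ is a tensor product of $2q$ two-term complexes, each given by $\phi$ or its transpose. It is thus enough to prove the following.

\emph{Claim.} Let $E_1,\dots,E_a$ be such two-term complexes. Let $N$ be a Cohen--Macaulay $B_j$-module of dimension $i\geq a$, with a system of parameters $c_1,\dots,c_i\in\fq B_j$. Then
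\[
h(E_1\otimes\dots\otimes E_a\otimes N/(c)N)\leq\rho^a\len(N/(c)N).
\]

We use induction on $a$, the case $a=0$ being clear. Since $\phi$ and its transpose have the same minors, we may assume that $E_1$ is given by $\phi$. The module $N_1=N/(c_1,\dots,c_{i-1})N$ is Cohen--Macaulay of dimension one. Normalizing the components of its support gives finitely many discrete valuations $w$, and positive integers $m_w$, such that
\[
\len(N_1/zN_1)=\sum_w m_w\,w(z)
\]
for every parameter $z$ on $N_1$.

Let $\phi'=U\phi V$ be the $s\times s$ matrix obtained from general matrices $U,V$ over $k$, and let $\Delta=\det\phi'$. By the Cauchy--Binet formula, $w(\Delta)=w(\fd)$ for each $w$. By Lemma~\ref{lem:fitting},
\[
w(\Delta)=w(\fd)\leq\delta r^2\,w(\fq)\leq\delta r^2\,w(c_i).
\]
So $\Delta$ is a parameter on $N_1$. On a one-dimensional Cohen--Macaulay module, an injective square matrix and its determinant have cokernels of the same length \cite[Appendix A.2]{fulton}. Hence
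\begin{equation}\label{eqn:det}
\len\coker(\phi'\otimes N_1)=\len(N_1/\Delta N_1)\leq\delta r^2\len(N/(c)N).
\end{equation}
Moreover $\Delta$ is a nonzerodivisor on $N$. So $\phi'\otimes N$ is injective, and its cokernel $N'$ is Cohen--Macaulay of dimension $i-1$. The elements $c_1,\dots,c_{i-1}$ are a system of parameters on $N'$, and $\bar N':=N'/(c_1,\dots,c_{i-1})N'$ is the module $\coker(\phi'\otimes N_1)$.

Let $E'$ be the two-term complex given by $\phi'$, and put
\[
Z=E_2\otimes\dots\otimes E_a\otimes N\otimes K(c_1,\dots,c_i).
\]
The complex $E_1$ has a filtration whose subquotients are $E'$ and two free modules of rank $r$. So
\[
h(E_1\otimes Z)\leq2r\,h(Z)+h(E'\otimes Z).
\]
By induction, $h(Z)\leq\rho^{a-1}\len(N/(c)N)$. The complex $E'\otimes Z$ is quasi-isomorphic to $E_2\otimes\dots\otimes E_a\otimes\bar N'\otimes K(c_i)$. By induction applied to $N'$, we get $h(E'\otimes Z)\leq2\rho^{a-1}\len\bar N'$. Combining these bounds with \eqref{eqn:det} proves the claim.
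\end{proof}

Lemma~\ref{lem:minors} controls $A^{\otimes q}$ on Artinian quotients of $B_j$. We next measure how much is lost in passing to such a quotient.

Fix $d\geq1$. Let $G$ be the minimal graded free resolution of $(z_1,\dots,z_j)^d$ over $k[z]=k[z_1,\dots,z_j]$, with augmentation $\varepsilon\colon G\to k[z]$. It has length $j-1$, and $G_i$ is generated in degree $d+i$. By the Eliahou--Kervaire formula \cite{ek},
\[
\rank(G)\leq2^{j-1}\binom{d+j-1}{j-1}\leq\bigl(2(d+1)\bigr)^j.
\]
Map $k[z]$ to $B_j$ by $z_i\mapsto y_i$. Then $G\otimes B_j$ resolves $\fq^dB_j$. Let $\xi$ be the homotopy class of the composite
\[
G\otimes B_j\xrightarrow{\ \varepsilon\ }B_j\xrightarrow{\ 1\ }A\otimes B_j,
\]
and let $J_{j,d}\subseteq B_j$ be the annihilator of $\xi$. This ideal contains each $g_i^\delta$, so it has finite colength.

\begin{lemma}\label{lem:halving}
For any $q\geq1$ and any system of parameters $c_1,\dots,c_j$ of $B_j$ that lies in $J_{j,d}$,
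\[
h_j(A^{\otimes q})\leq j\,h\bigl(A^{\otimes q}\otimes B_j/\fq^dB_j\bigr)+2^{-j}h\bigl(A^{\otimes q}\otimes B_j/(c)\bigr).
\]
\end{lemma}

\begin{proof}
Put $W_i=A^{\otimes q}\otimes B_j\otimes K(c_1,\dots,c_i)$. This is a unital differential $A$-module through the first factor. So the map $\varepsilon\otimes\mathrm{id}\colon G\otimes W_i\to W_i$ factors through $\xi\otimes\mathrm{id}$. It follows that $J_{j,d}$ kills the kernel of $H(W_i)\to H(W_i/\fq^dW_i)$. Hence
\[
\len\bigl(c_{i+1}H(W_i)\bigr)\leq h(W_i/\fq^dW_i)\leq2^ih(W_0/\fq^dW_0).
\]
By Remark~\ref{rmk:basic}(2),
\[
2^{-i}h(W_i)\leq2^{-i-1}h(W_{i+1})+h(W_0/\fq^dW_0).
\]
Now sum over $0\leq i<j$.
\end{proof}

The next lemma is where two different dimensions interact. We move the $j$-dimensional section in an $l$-dimensional family. The single class $\xi$ then produces many independent classes in dimension $j+l$.

\begin{lemma}\label{lem:binary}
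Suppose that $2\leq j\leq l+1$ and $j+l\leq n$. Then
\[
\binom{d+l}{l}\len(B_j/J_{j,d})\leq\bigl(2n(d+1)\bigr)^j\,h_{j+l}(A).
\]
\end{lemma}

\begin{proof}
Regard $z_1,\dots,z_j$ and $w_0,\dots,w_l$ as the coefficients of binary forms of degrees $j-1$ and $l$. The $j+l$ coefficients of their product generate a polynomial ring $S\subseteq k[z,w]$. They define a finite map $\PP^{j-1}\times\PP^l\to\PP^{j+l-1}$ of degree $\binom{j+l-1}{j-1}\leq n^j$.

For $0\leq i\leq l$, the K\"unneth formula shows that no line bundle $\cO(u,u-i)$ has intermediate cohomology. By Horrocks' splitting criterion, the $S$-module
\[
C_i=\bigoplus_u k[z]_u\otimes k[w]_{u-i}
\]
is therefore free of rank at most $n^j$. Let $G^*=\Hom(G,k[z])$, and consider the complex of $S$-modules
\[
Q=\bigoplus_u(G^*)_u\otimes k[w]_{u+d}\ \subseteq\ G^*\otimes_kk[w],
\]
where the subscripts denote internal degree. Its $i$th term is a sum of $\rank(G_i)$ copies of $C_i$, and $i\leq j-1\leq l$. So $Q$ is a bounded complex of free $S$-modules with
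\[
\rank(Q)\leq\bigl(2n(d+1)\bigr)^j.
\]
The element $\varepsilon\in G^*$ is a cycle of internal degree $0$. Thus $\varepsilon\otimes w^\gamma$ is a cycle of $Q$ for each of the $\binom{d+l}{l}$ monomials $w^\gamma$ of degree $d$.

Put $B'=B_{j+l}$, and map the variables of $S$ to $y_1,\dots,y_{j+l}\in B'$. Set $w_0=1$ and $k'=k(w_1,\dots,w_l)$. Multiplication by a nonzero binary form is injective, so $S\otimes k'\to k'[z]$ is the quotient by $l$ independent linear forms. Let
\[
B=B'(w_1,\dots,w_l)\otimes_{S\otimes k'}k'[z]
\]
be the corresponding quotient. A linear change of the first $j+l$ rows of $t$, with coefficients in $k'$, gives an $R$-algebra isomorphism $B\cong B_j(w_1,\dots,w_l)$ that takes $z_i$ to $y_i$. Consequently the class $\xi=[1\otimes\varepsilon]\in H(A\otimes G^*\otimes B)$ satisfies
\[
\len_B(B\xi)=\len(B_j/J_{j,d}).
\]

The inclusion of $Q$ induces a $B'$-linear map
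\[
H\bigl(A\otimes(Q\otimes_SB')\bigr)\longrightarrow H(A\otimes G^*\otimes B).
\]
By Remark~\ref{rmk:basic}(1), its source has length at most $\rank(Q)\,h_{j+l}(A)$. Its image contains $V=\sum_\gamma B'w^\gamma\xi$. It remains to show that $\len_{B'}V\geq\binom{d+l}{l}\len_B(B\xi)$.

The maximal ideals of $B'$ and $B$ are both generated by $\fm$. Their residue fields are $k(t)$ and $k(t,w_1,\dots,w_l)$. For each $i$, choose elements $b_\alpha\in\fm^i$ such that the $b_\alpha\xi$ form a basis of $\fm^iB\xi/\fm^{i+1}B\xi$ over the larger field. The elements $b_\alpha w^\gamma\xi$ lie in $V$, and their images in this quotient are linearly independent over $k(t)$. Summing over $i$ gives the required bound.
\end{proof}

\section{Proof of Main Results}

\begin{proof}[Proof of Theorem~\ref{thm:growth}]
Choose the Frobenius pullback, the ideal $\fq$ and the integer $\delta\leq8n^6$ as in Proposition~\ref{prop:choice}. Lemma~\ref{lem:minors} applies with $\rho=32n^6r^2$, and $\rho^2=2^L$.

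The lower bound in (1) is part of Proposition~\ref{prop:choice}. Multiplication by each $g_i^\delta$ is null-homotopic on $A$. So for $j\geq L$, Remark~\ref{rmk:basic}(2) and Lemma~\ref{lem:minors} give
\[
h_j(A)\leq h\bigl(A\otimes B_j/(g_1^\delta,\dots,g_j^\delta)\bigr)\leq2^L\delta^j\mu\leq(2\delta)^j\mu.
\]
This is the upper bound in (1).

For (2), let $L\leq j\leq n/b$, and set
\[
l=(b-1)j,\qquad\sigma=\sigma_{bj},\qquad d=\lceil2l\sigma\rceil.
\]
By (1) we have $d+1\leq34n^7$, so $2n(d+1)\sigma\leq1088\,n^{14}\leq n^{15}$. Also $\binom{d+l}{l}\geq(2\sigma)^l$ and $2^l\geq n^{15j}$. Lemma~\ref{lem:binary} now gives
\[
\len(B_j/J_{j,d})\leq\frac{(2n(d+1))^j\,\sigma^{j+l}\mu}{(2\sigma)^l}=\frac{(2n(d+1)\sigma)^j}{2^l}\,\mu\leq\mu.
\]
So the ideal $J=J_{j,d}\cap\fq B_j$ has colength at most $2\mu$. Let $c_1,\dots,c_j$ generate a minimal reduction of $J$. Since $B_j$ is Cohen--Macaulay, Lemma~\ref{lem:lech} gives
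\[
\len\bigl(B_j/(c)\bigr)=\mult(J)\leq3\,j!\,n^j\mu\leq3n^{2j}\mu\leq3\sigma^j\mu.
\]

Let $q$ be the largest power of $p$ with $q\leq j/L$. Then $2q\leq j$ and $\rho^{2q}\leq2^j$. The ring $B_j/\fq^dB_j$ has a filtration with $\binom{d+j-1}{j}$ subquotients, each isomorphic to $B_j/\fq B_j$. As $d+j\leq2bj\sigma$, we have
\[
\binom{d+j-1}{j}\leq\Bigl(\frac{3(d+j)}{j}\Bigr)^j\leq(6b\sigma)^j.
\]
Apply Lemma~\ref{lem:halving}, and bound both of its terms by Lemma~\ref{lem:minors}. We obtain
\[
h_j(A^{\otimes q})\leq2^j\bigl(j(6b\sigma)^j+3\cdot2^{-j}\sigma^j\bigr)\mu\leq(24b\sigma)^j\mu.
\]
On the other hand, Lemma~\ref{lem:tate} gives $h_j(A^{\otimes q})\geq(q\sigma_j)^j\mu$. Hence $q\sigma_j\leq24b\,\sigma_{bj}$. Since $q>j/(pL)$, this proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $X=(\phi,\psi)$ be a matrix factorization with $\coker\phi=M$, so that $\det\phi$ is a unit times $f^r$. The support of $H(\End X)$ is the nonfree locus of $M$. Localize $P$ at a minimal prime of this support; it has height at least $c+1$. Then complete, extend the residue field to its algebraic closure, and remove the trivial summands of $X$. The last step can only decrease $r$. We obtain an isolated factorization over a power series ring in at least $c+1$ variables.

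Reducing modulo a linear form that does not divide $f$ gives an isolated factorization of the same rank in one fewer variable. So we may assume that there are exactly $n=c$ variables. The desired inequality is trivial if $p>n$, and it holds for $3\leq n<1088$ if $C$ is large enough. We may therefore apply Theorem~\ref{thm:growth}.

Put $j_0=\lceil24bpL\rceil$ and $j_i=b^ij_0$. We claim that
\begin{equation}\label{eqn:final}
n\leq b^2j_0\exp\sqrt{10\log n\,\log b}.
\end{equation}
This is clear if $j_0>n$. Otherwise let $m$ be the largest integer with $j_m\leq n$. Theorem~\ref{thm:growth}(2) gives $\sigma_{j_{i+1}}\geq b^i\sigma_{j_i}$ for $0\leq i<m$. Combining this with Theorem~\ref{thm:growth}(1), we get
\[
b^{m(m-1)/2}\leq\sigma_{j_m}/\sigma_{j_0}\leq16n^4\leq n^5.
\]
So $m-1\leq\sqrt{10\log n/\log b}$. Since $n<b^{m+1}j_0$, this proves \eqref{eqn:final}.

Finally, $b=O(\log n)$ and $L=O\bigl((1+\log_2r)\log n\bigr)$, with absolute implied constants. Thus \eqref{eqn:final} gives
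\[
n\leq p\,(1+\log_2r)\exp\bigl(C\sqrt{\log n\,\log\log n}\,\bigr)
\]
for an absolute constant $C$.
\end{proof}

The graded case gives a splitting criterion in the direction of \cite[Conjecture B]{bgs}. Let $C$ be as in Theorem~\ref{thm:main}, and define $r_p(n)$ by
\[
1+\log_2r_p(n)=\frac{n}{p\cdot\exp\bigl(C\sqrt{\log n\,\log\log n}\,\bigr)}.
\]

\begin{cor}\label{cor:acm}
Let $V\subseteq\PP^n_k$ be a smooth hypersurface of any degree, with $n\geq3$.
\begin{enumerate}
\item Let $\mathcal E$ be a vector bundle on $V$ with $H^i(V,\mathcal E(a))=0$ for all $0<i<n-1$ and all $a\in\ZZ$. If $\rank\mathcal E<r_p(n)$, then $\mathcal E$ is a direct sum of line bundles $\cO_V(a)$.
\item Let $Z\subseteq V$ be an arithmetically Cohen--Macaulay subscheme of codimension two in $V$. If its homogeneous ideal in $V$ has at most $r_p(n)$ generators, then $Z$ is the intersection of $V$ with an arithmetically Cohen--Macaulay subscheme of codimension two in $\PP^n$.
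\end{enumerate}
\end{cor}

\begin{proof}
The cone over $V$ has dimension $n$ and is regular away from the vertex. By Theorem~\ref{thm:main}, every graded MCM module on it of rank less than $r_p(n)$ is free. For (1), apply this to $\bigoplus_aH^0(V,\mathcal E(a))$. For (2), apply it to the first syzygy module of the ideal of $Z$. This shows that $Z$ is defined by the maximal minors of a Hilbert--Burch matrix. A lift of that matrix to the polynomial ring defines the required subscheme.
\end{proof}

\begin{remark}
Suppose that $P$ has mixed characteristic $p$, that $P/pP$ is regular, and that $M$ is nonfree but locally free on the punctured spectrum of $P/f$. Reducing the factorization modulo $p$ and arguing as above gives the bound of Theorem~\ref{thm:main} with $c=\dim P/f$.
\end{remark}

The main loss in our argument is the polynomial gap between the two bounds in Theorem~\ref{thm:growth}(1). It forces us to apply \eqref{eqn:principle} many times, and each application multiplies the dimension by $b$.

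\begin{question}
Can $\fq$ in Theorem~\ref{thm:growth} be chosen so that $\sigma_{bj}/\sigma_j$ is bounded by a power of $\log n$ when $j=\lfloor n/b\rfloor$? This would improve the exponent in Theorem~\ref{thm:main} to $c/\bigl(p(\log c)^{O(1)}\bigr)$.
\end{question}

The factor $p$ enters because the Tate construction needs at least $p$ tensor factors.

\begin{question}
Does Theorem~\ref{thm:main} hold without the factor $p$, and does it hold in characteristic zero?
\end{question}

\end{document}
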